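\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\r{\mathbb{R}}
\def\z{\mathbb{Z}}
\def\c{\mathbb{C}}
\def\s{\mathbb{S}}
\def\p{\mathbb{P}}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\begin{document}

\title{Generic singularities of Hamiltonian-minimal Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Schoen and Wolfson conjectured that the cone of type $(2,1)$ is the only non-flat tangent cone of area-minimizing Lagrangian surfaces. This was recently disproved. We show that the conjecture is true for a generic compatible metric on any closed symplectic 4-manifold, and for a generic metric in any Kaehler class of a compact complex surface. For such a metric, every Lagrangian stationary surface with isolated conical singularities, minimizing or not, covers a surface that has no branch points and whose singular points are all of type $(2,1)$. For Hamiltonian-minimal surfaces, we bound the remaining singularities in terms of the first Betti number.
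\end{abstract}

\section{Introduction}

Let $(N,\omega)$ be a symplectic 4-manifold with a compatible metric $g=\langle,\rangle$ and almost complex structure $J$, so that $\omega=\langle J\cdot,\cdot\rangle$. An immersed surface $\ell:\Sigma\rightarrow N$ is {\em Lagrangian} if $\ell^*\omega=0$. Following Oh [O], it is {\em Hamiltonian-minimal} ({\em H-minimal}) if its area is critical under Hamiltonian deformations, that is, if ${\rm div}\,JH=0$. It is {\em Lagrangian stationary} if its area is critical under all deformations through Lagrangian surfaces.

Castro, Li and Urbano [CLU] construct H-minimal cones in complex Euclidean space from Legendrian submanifolds of spheres. In $\c^2$ the links of such cones are the Legendre curves
\[
\gamma_{p,q}(\theta)=\frac{1}{\sqrt{p+q}}\left(\sqrt q\,e^{ip\theta},\sqrt p\,e^{-iq\theta}\right),\qquad p,q=1,2,\dots
\]
We say that the cone over $\gamma_{p,q}$ has {\em type} $(p,q)$. The types $(p,q)$ and $(q,p)$ differ only by orientation. The type $(k,k)$ is a plane covered $k$ times, which is the model of a branch point.

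These cones were found by Schoen and Wolfson [SW], who proposed to represent Lagrangian homology classes by minimizing area among Lagrangian surfaces. They proved that their minimizers are immersed outside finitely many points, each of which is a branch point or has a tangent cone with $|p-q|=1$. They also conjectured that only the cone of type $(2,1)$ is minimizing (see [LW], where the conjecture is recorded). Wolfson [Wo] showed that singular points occur even in K3 surfaces, and Gaia, Orriols and Rivi\`ere [GOR] constructed H-minimal discs with several of them. In 2026, Gaia, Li and Orriols [GLO] proved that every cone of type $(q+1,q)$ minimizes area among Lagrangian discs. So the conjecture is false, and minimizers can have infinitely many types of singular points.

Our purpose is to prove that the conjecture is nevertheless true for generic metrics, and that branch points disappear as well. We call a surface {\em simple} if its injective points are dense. The main result (Theorem 1) is the following.

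\medskip
{\em For a generic compatible metric on a closed symplectic 4-manifold, every simple Lagrangian stationary surface with isolated conical singularities is an immersion outside finitely many points, and these are all of type $(2,1)$. The same holds for a generic metric in a Kaehler class.}
\medskip

No assumption is made on the stability, the genus, the area or the orientability of the surface. A surface which is not simple is a branched covering of a simple one (Lemma 2). The result therefore applies to all the minimizers of Schoen and Wolfson (Corollaries 1 and 2). For surfaces which are only H-minimal we obtain
\[
\sum_i(p_i+q_i-3)\leq \tfrac12\, b_1(\Sigma),
\]
where the sum runs over the branch points and the singular points. The points of type $(2,1)$ cannot be eliminated, and the conclusion fails for the Fubini-Study metric of $\c\p^2$ (Remarks 1 and 2). The theorem gives no information about a prescribed metric, nor about minimizing currents that are not parametrized by compact surfaces.

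The proof rests on an index formula (Proposition 1): a point of type $(p,q)$ imposes exactly $2(p+q-3)$ conditions on the deformations of the surface. The general strategy is that of the bumpy metric theorems of White [Wh] and Moore [M] for minimal submanifolds. Deforming a conical singularity by moving a frame at its vertex, and counting with the theory of Lockhart and McOwen [LM], follows Joyce's treatment of special Lagrangian singularities [J]. The linear first order system used in Lemma 1 appears in [HR] and [GOR], and the function $f$ below is the Lagrange multiplier used in [GOR].

\section{H-minimal surfaces with isolated singularities}

From now on $N$ is closed, and $\cal G$ is one of the following spaces, with the $C^\infty$ topology:
\begin{enumerate}
\item[(a)] the metrics compatible with a fixed symplectic form on $N$;
\item[(b)] the Kaehler metrics in a fixed Kaehler class on a complex surface $N$.
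\end{enumerate}
In case (a), fix $g_*\in\cal G$. Then the elements of $\cal G$ are the metrics $g_*(e^B\cdot,\cdot)$, where $B$ is symmetric and anticommutes with $J_*$. In case (b) they are given by potentials of mean zero. In both cases we regard $\cal G$ as an open subset of a separable Fr\'echet space $E$, and the class $[\omega]$ does not depend on $g\in\cal G$. We write $\exp$ for the exponential map of a fixed auxiliary metric.

Let $\ell$ be a Lagrangian immersion and let $H$ be the trace of its second fundamental form. The map $\xi\mapsto\ell^*(\iota_\xi\omega)$ identifies normal vectors with covectors. Hence there is a unique 1-form $\tau$ such that
\begin{equation}\label{tau}
\langle H,\xi\rangle\,dA+\tau\wedge\ell^*(\iota_\xi\omega)=0\qquad\mbox{for all }\xi .
\end{equation}
On a non-orientable surface, $\tau$ and its primitives take values in the orientation line bundle; this will be understood throughout. The first variation of area is $\int\tau\wedge\ell^*(\iota_\xi\omega)$. Hamiltonian deformations correspond to exact forms $\ell^*(\iota_\xi\omega)$, and Lagrangian deformations to closed ones. Using deformations with compact support and Poincar\'e duality, we see that {\em $\ell$ is H-minimal if and only if $\tau$ is closed, and Lagrangian stationary if and only if $\tau$ is exact.}

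Let $\Omega$ be a local $(2,0)$-form on $N$, equal to $dz_1\wedge dz_2$ in some unitary frame. The Lagrangian angle $\beta$ is defined by $\ell^*\Omega=e^{i\beta}dA$. Differentiating $\Omega$ on an orthonormal tangent frame gives $d\beta(v)=\langle H,Jv\rangle$, up to terms in $\nabla\Omega$ and $\nabla J$. Thus, if $\tau=df$ and $z$ is a conformal coordinate,
\begin{equation}\label{dbar}
\partial_{\bar z}(f+i\beta)=R(\ell,d\ell),\qquad |R|\leq C|d\ell| ,
\end{equation}
where $R$ is a smooth function of the 1-jet of the immersion.

Put $z=e^{s+i\theta}$, $\alpha=\sqrt{pq}$ and $m=p-q$. The cone of type $(p,q)$ is parametrized conformally by
\[
u_{p,q}(z)=\rho\,\gamma_{p,q}(\theta),\qquad \rho=e^{\alpha s},
\]
and it has $e^{i\beta}=-ie^{im\theta}$ and $\tau=m\,ds$.

\begin{definition}
Let $\Sigma$ be a closed connected surface with a conformal structure. A {\em singular H-minimal surface} is a continuous map $\ell:\Sigma\rightarrow N$ which is a conformal H-minimal Lagrangian immersion outside a finite set $S$, and for which every $x\in S$ has a {\em type} $(p,q)$ in the following sense. Let $z$ be a conformal coordinate centered at $x$. Then every sequence $r_n\rightarrow0$ has a subsequence along which
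\[
\lambda_n^{-1}\exp_{\ell(x)}^{-1}\ell(r_nz)\longrightarrow U u_{p,q}(z)\quad\mbox{in }C^\infty_{loc}(\c\setminus\{0\}),
\]
for some $\lambda_n>0$ and some unitary map $U:\c^2\rightarrow T_{\ell(x)}N$.

We say that $\ell$ is {\em Lagrangian stationary} if $\tau$ is exact on $\Sigma^*=\Sigma\setminus S$. We say that it is {\em simple} if the points $x$ with $\ell^{-1}(\ell(x))=\{x\}$ are dense in $\Sigma$.
\end{definition}

The definition asks neither for uniqueness of the tangent cone nor for a rate of convergence. Both are automatic.

\begin{lemma}
Let $x\in S$ have type $(p,q)$. After rescaling $z$, there are a unitary map $U$ and $\eta>0$ such that $\ell=\exp_{\ell(x)}(Uu)$ near $x$, with
\begin{equation}\label{rate}
u-u_{p,q}=O(\rho^{1+\eta}),\qquad \tau-m\,ds=O(\rho^\eta),
\end{equation}
and the same estimates hold for all derivatives in $(s,\theta)$. If $p=q=1$, then $\ell$ is a smooth immersion at $x$.
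\end{lemma}
{\it Proof:\/} Write $\ell=\exp_{\ell(x)}(Uu)$ for some unitary $U$, and let $M(s)$ be the $L^2$ norm of $u(s,\cdot)$. By Definition 1, as $s\rightarrow-\infty$,
\[
M'/M\rightarrow\alpha,\qquad \tau-m\,ds\rightarrow0,\qquad d\beta-m\,d\theta\rightarrow0,
\]
and each derivative of $u$ in $(s,\theta)$ is $O(M)$. In particular $M=e^{\alpha s+o(s)}$. The closed form $\tau$ has zero period around $x$, so $\tau=df$ there.

The function $G=f+i\beta-m\log z$ is single valued and $o(|s|)$. Since $\alpha\geq1$, (\ref{dbar}) shows that $\partial_{\bar z}G\in L^4$ near $z=0$. Its Cauchy transform is of class $C^{1/2}$. It differs from $G$ by a holomorphic function which is $o(|\log|z||)$, and so has a removable singularity. Hence $G={\rm const}+O(|z|^{1/2})$. Multiplying $U$ by a unit scalar, we may assume that $e^{i\beta}=-ie^{im\theta}+O(|z|^{1/2})$.

For the flat structure of $\c^2$, a conformal Lagrangian map with angle $\beta$ satisfies $\partial_\theta(u_1,u_2)=e^{i\beta}\partial_s(-\bar u_2,\bar u_1)$. In our chart the structure is flat up to $O(|u|)$. So $X=u_1$ and $Y=\bar u_2$ satisfy
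\[
X_\theta=ie^{im\theta}Y_s+O(e^{(\alpha+1/3)s}),\qquad Y_\theta=ie^{-im\theta}X_s+O(e^{(\alpha+1/3)s}).
\]
Let $w_k$ be the pair formed by the coefficient of $e^{ik\theta}$ in $X$ and that of $e^{i(k-m)\theta}$ in $Y$. Then
\[
w_k'=B_kw_k+\varepsilon_k,\qquad B_k=\begin{pmatrix}0&k-m\\k&0\end{pmatrix},\qquad \Big(\sum_k|\varepsilon_k|^2\Big)^{1/2}=O(e^{(\alpha+1/3)s}).
\]
The eigenvalues of $B_k$ are $\pm\sqrt{k(k-m)}$. Jordan blocks occur only for the eigenvalue zero, and the eigenbases are uniformly well conditioned for large $|k|$. Choose $0<\sigma<1/3$ so that no eigenvalue lies in $(\alpha,\alpha+\sigma]$.

We apply variation of constants. The components with eigenvalue greater than $\alpha+\sigma$ are integrated from a fixed $s_0$, and they contribute $O(e^{(\alpha+\sigma)s})$. In the other components we integrate the error from $-\infty$, which contributes $O(e^{(\alpha+1/3)s})$ and leaves a solution of the homogeneous system. Since $M=e^{\alpha s+o(s)}$, the components of this solution whose eigenvalues have real part less than $\alpha$ vanish. Therefore
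\[
u=e^{\alpha s}\gamma(\theta)+O(e^{(\alpha+\sigma)s})\quad\mbox{in }L^2(\s^1)
\]
for some $\gamma$, and $\gamma\neq0$ by the lower bound on $M$. By Definition 1, $\gamma$ is a positive multiple of a unitary image of $\gamma_{p,q}$. Changing $U$ and rescaling $z$, we get $\gamma=\gamma_{p,q}$.

The function $e^{-\alpha s}u-\gamma$ has bounded derivatives of all orders, and it is $O(e^{\sigma s})$ in $L^2(\s^1)$. By interpolation, each of its derivatives is $O(e^{\sigma s/2})$. This gives the first estimate in (\ref{rate}). The second follows, because $\tau$ is invariant under dilations and depends smoothly on the 2-jet of the immersion.

If $p=q=1$, then (\ref{rate}) shows that $\ell$ is a $C^{1,\eta}$ immersion at $x$, and that $f+i\beta$ is continuous. Thus (\ref{dbar}) holds weakly across $x$, and $f\in C^{1,\eta}$. By (\ref{tau}) and conformality, $\Delta\ell$ is a smooth function of $(\ell,d\ell,df)$. Hence $\ell\in C^{2,\eta}$, and iteration gives smoothness.$_\diamondsuit$
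\vspace{0.2cm}

We may therefore assume that $p+q\geq3$ at all points of $S$. The next result is the analogue of the usual factorization of pseudoholomorphic curves.

\begin{lemma}
Every singular H-minimal surface is of the form $\ell=\ell'\circ\pi$, where $\pi:\Sigma\rightarrow\Sigma'$ is a conformal branched covering and $\ell'$ is a simple singular H-minimal surface. If $\pi$ has local degree $k$ at a point of type $(p,q)$, the image point has type $(p/k,q/k)$. If $\ell$ is Lagrangian stationary, so is $\ell'$.
\end{lemma}
{\it Proof:\/} By Lemma 1 each point is isolated in its fiber, so $\ell^{-1}(\ell(S))$ is finite. Let $\Sigma_1$ be its complement. Let $Z\subset\Sigma_1\times\Sigma_1$ be the set of pairs at which the images of $\ell$ have the same germ. This is an equivalence relation, and locally it is the graph of a conformal diffeomorphism.

We claim that $Z$ is closed. At a limit pair the two sheets are tangent. In a Darboux chart they are the graphs of $dF_1$ and $dF_2$ over the same disc, and $F=F_1-F_2$ may be assumed to vanish on an open subset. The equation $d\tau=0$ is quasilinear of fourth order in the potential, and its principal part is the square of the induced Laplacian. In isothermal coordinates for the first sheet we obtain
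\[
|\Delta^2F|\leq C\sum_{k\leq3}|\nabla^kF| .
\]
A solution of this inequality on a connected domain which vanishes on an open set vanishes identically [P]. This proves the claim.

Consequently the projection $Z\rightarrow\Sigma_1$ is a proper local diffeomorphism. So $\Sigma_1/Z$ is a surface and $\pi:\Sigma_1\rightarrow\Sigma_1/Z$ is a finite conformal covering. The quotient has finite topological type, and its ends are covered by punctured discs, so they are conformally punctured discs too. Filling them in gives $\Sigma'$, and $\pi(z)=z^k$ in suitable coordinates at the punctures. The map $\ell$ descends to $\ell'$. The limits in Definition 1 are invariant under $z\mapsto e^{2\pi i/k}z$. Hence $k$ divides $p$ and $q$, and $\ell'$ has type $(p/k,q/k)$.

Near a point of $\Sigma_1/Z$ only finitely many other sheets of $\ell'$ can meet the given one. By construction, each does so in a closed set with empty interior. Thus $\ell'$ is simple. Finally, if $\pi^*\tau'=df$, the average of $f$ over the fibers of $\pi$ is a primitive of $\tau'$.$_\diamondsuit$

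\section{Deformations with prescribed singularities}

We fix the following data:
\begin{itemize}
\item a closed connected surface $\Sigma$ and a set $S=\{x_1,\dots,x_r\}$;
\item types $(p_i,q_i)$ with $p_i+q_i\geq3$;
\item an integer $n\geq2$, and coordinates $(s,\theta)\in(-\infty,-n]\times\s^1$ on disjoint punctured neighborhoods of the $x_i$, which we call the {\em ends}.
\end{itemize}
Up to diffeomorphism there are countably many choices. Put $\eta_0=1/n$. Choose a metric on $\Sigma^*$ equal to $ds^2+d\theta^2$ on the ends, with area element $d\mu$, and a positive function $\rho$ equal to $e^{\alpha_is}$ on the $i$-th end. We write $W^k_\delta=\rho^\delta\,W^{k,2}$ for the weighted Sobolev spaces of this metric.

Let $\cal P$ be the set of all tuples $(g,\ell,(U_i),(u_i))$ with the following properties. The metric $g$ belongs to $\cal G$. The map $\ell$ is a reparametrization of a simple singular H-minimal surface for $g$. Each $U_i:\c^2\rightarrow T_{\ell(x_i)}N$ is unitary, and on the $i$-th end
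\[
\ell=\exp(U_iu_i),\qquad u_i-u_{p_i,q_i}\in W^k_{1+\eta_0}\quad\mbox{for all }k .
\]
We give $\cal P$ the topology of convergence of $g$ in $C^\infty$, of $\ell$ in $C^\infty_{loc}(\Sigma^*)$, of the $U_i$, and of the $u_i$ in these norms. It is separable and metrizable. By Lemma 1, every simple singular H-minimal surface occurs in one of the countably many spaces $\cal P$.

Fix a point of $\cal P$, with metric $g_0$, surface $\ell_0$ and form $\tau_0$. Fix also $0<\eta<\eta_0$, to be taken small. We are going to describe the nearby surfaces as zeros of a Fredholm map.
\vspace{0.2cm}

{\it The frames.} For a given $g$, the pairs formed by a point of $N$ and a unitary frame at that point form a manifold of dimension 8. The circle $\{{\rm diag}(e^{ip_it},e^{-iq_it})\}$ acts freely, up to a finite kernel, on these pairs, and it acts on $u_{p_i,q_i}$ by rotating $\theta$. Choose a family of frames $U_i(g,c_i)$, with $c_i\in\r^7$ small, which is transverse to this action and passes through the given frame at $(g_0,0)$. We take it to depend smoothly on $c_i$ and on the value of $g$ at the base point of the frame. Put $\Psi_i^{g,c}=\exp\circ\,U_i(g,c_i)$. In this chart, $g$ and $\omega$ are standard at the origin.

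{\it The surfaces.} Let $T$ be the restriction of $\exp$ to the normal vectors $\xi$ of $\ell_0$ with $|\xi|<\epsilon\rho$. Define $T_{g,c}$ to be $T$ outside the ends, and
\[
T_{g,c}=\Psi_i^{g,c}\circ(\Psi_i^{g_0,0})^{-1}\circ T
\]
far out on the $i$-th end. In between, interpolate in the chart $\Psi_i^{g_0,0}$ with a fixed cutoff function on $\Sigma^*$. For $\epsilon$ small and $(g,c)$ near $(g_0,0)$, this is a local diffeomorphism. After dilation by $\rho^{-1}$, it and its local inverses have uniformly bounded derivatives, since the link $\gamma_{p_i,q_i}$ is a compact immersed curve. A small normal field $\xi$ gives the immersion $\ell=T_{g,c}\circ\xi$.

{\it The multiplier.} Let $\theta_1,\dots,\theta_b$, with $b=b_1(\Sigma)$, be closed forms which vanish near $S$ and give a basis of $H^1(\Sigma)$ with coefficients in the orientation bundle. Put
\[
\vartheta=\tau_0+d\varphi+\sum_j a_j\theta_j .
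\]
Here $\varphi$ belongs to $W^3_\eta$ after subtracting a constant on each end. If $\Sigma$ is orientable, we require that $\varphi$ vanish at a fixed point of $\Sigma^*$.

Let $\cal X$ be the Banach space of all $x=(\xi,\varphi,c,a)$, with $\xi\in W^4_{1+\eta}$, $c\in\r^{7r}$ and $a\in\r^b$. Let ${\cal X}_0$ be the subspace where $a=0$.

{\it The equation.} For $(g,x)$ near $(g_0,0)$ define ${\cal F}=({\cal F}_1,{\cal F}_2)$ by
\begin{equation}\label{F}
{\cal F}_1(\zeta)\,d\mu=\langle H,\hat\zeta\rangle\,dA+\vartheta\wedge\ell^*(\iota_{\hat\zeta}\omega),\qquad {\cal F}_2\,d\mu=-\ell^*\omega .
\end{equation}
Here $\zeta$ is a normal vector of $\ell_0$, $\hat\zeta=\frac{d}{dt}|_{t=0}T_{g,c}(\xi+t\zeta)$, and all quantities refer to $g$. Locally $\vartheta=df$, and then $-\cal F$ is the Euler-Lagrange operator, in the variables $(\xi,\varphi)$, of the functional
\begin{equation}\label{lag}
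{\rm Area}(\ell)+\int f\,\ell^*\omega .
\end{equation}

Let ${\cal Y}=W^2_{1+\eta}\times W^3_{2+\eta}$ if $\Sigma$ is not orientable. If it is orientable, let $\cal Y$ be the hyperplane of this space on which the second component has integral zero.

Let us check that $\cal F$ takes values in $\cal Y$. Far out on an end, write $\ell=\Psi^{g,c}_i(u)$; the map $u$ does not depend on $(g,c)$. The quantities $\rho^{-1}{\cal F}_1$ and $\rho^{-2}{\cal F}_2$ are smooth functions of $\theta$, of $\rho$, of the parameters, of $\vartheta-m_i\,ds$, and of the jet of $\rho^{-1}(u-u_{p_i,q_i})$. The jet has order two for ${\cal F}_1$ and order one for ${\cal F}_2$, and ${\cal F}_2$ does not involve $\vartheta$. These functions vanish when $\rho$, $\vartheta-m_i\,ds$ and the jet are all zero, because the cone solves the equation in $\c^2$. Since $W^{2,2}$ is an algebra of bounded functions on the cylinder and $\eta<\eta_0<1$, $\cal F$ has the stated weights. In the orientable case $\int\ell^*\omega=0$, because $\ell$ is homotopic to $\ell_0$ and $[\omega]$ is fixed.

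The same description shows that $\cal F$ is continuous. It also shows that $\cal F$ is differentiable in $x$ and in any finite number of directions of $E$, with derivatives continuous in $(g,x)$.

\begin{lemma}
Let $\cal V$ be a neighborhood of $(g_0,0)$ in ${\cal G}\times\cal X$. For every point $(g,\ell,\dots)$ of $\cal P$ close enough to the given one, there is $x$ such that $(g,x)\in\cal V$ and ${\cal F}(g,x)=0$. If $\ell_0$ and $\ell$ are Lagrangian stationary, then $x\in{\cal X}_0$.
\end{lemma}
{\it Proof:\/}  The $i$-th frame of $\ell$ is $U_i(g,c_i)$ composed with a small element of the circle, for some small $c_i$. We remove this element by rotating $\theta$ on the end and cutting off the rotation on a compact set.

Now $\ell$ is close to $T_{g,c}\circ0$ on compact sets. On each end, in the chart $\Psi_i^{g,c}$, the two maps differ by a small element of $W^k_{1+\eta_0}$, where $k$ is as large as we wish. By the uniform bounds on the local inverses of $T_{g,c}$, we can write $\ell=T_{g,c}\circ\tilde\ell$. The projection of $\tilde\ell$ to $\Sigma^*$ is a diffeomorphism, and it differs from the identity by a small element of $W^k_{\eta_0}$. After reparametrizing by its inverse, $\tilde\ell$ is a section $\xi$, which is small in $W^4_{1+\eta}$.

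The form $\tau$ of this parametrization is closed, and $\tau-\tau_0$ is small in $W^2_\eta$. Because it decays, its periods around the ends vanish. Hence $\tau-\tau_0=d\varphi+\sum a_j\theta_j$ with $a$ small. Integrating from $s=-\infty$ shows that $\varphi$ is a small element of the required space. By (\ref{tau}), ${\cal F}(g,x)=0$. If $\tau$ and $\tau_0$ are exact, then $a=0$.$_\diamondsuit$
\vspace{0.2cm}

We now recall what we need from [LM]. Let $L$ be a system on a manifold with cylindrical ends which is elliptic in the sense of Douglis and Nirenberg, and whose coefficients converge on each end to those of a translation invariant elliptic system. The {\em indicial roots} of an end are the numbers $\nu$ for which the limit system has a non-zero solution $e^{\nu s}v(\theta)$. The multiplicity of $\nu$ is the dimension of the space of solutions of the form $e^{\nu s}$ times a polynomial in $s$. Then $L$ is Fredholm between the Sobolev spaces with exponential weights, provided that on no end the exponent is the real part of an indicial root. Its kernel and its index do not depend on the order of differentiability. When the exponents are increased, the index decreases by the total multiplicity of the roots that are crossed.

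\begin{proposition}
Let $\eta$ be small and put $D=\sum_i(p_i+q_i-3)$. Then $d_x{\cal F}(g_0,0):{\cal X}\rightarrow\cal Y$ is Fredholm of index $b_1(\Sigma)-2D$. Its restriction to ${\cal X}_0$ has index $-2D$.
\end{proposition}
{\it Proof:\/} Consider first the linearization in the variables $(\xi,\varphi)$ only, with $\varphi\in W^3_\eta$ and no normalization:
\[
L:W^4_{1+\eta}\times W^3_\eta\longrightarrow W^2_{1+\eta}\times W^3_{2+\eta}.
\]
It is the Hessian of (\ref{lag}) up to sign, so it is formally self-adjoint with respect to $d\mu$. If normal vectors are identified with tangent ones by $J$ followed by a rotation of angle $\pi/2$, its principal part is the Stokes operator $(\xi,\varphi)\mapsto(-\Delta\xi+\nabla\varphi,\,{\rm div}\,\xi)$, up to non-zero factors. So $L$ is elliptic.

Replace $\varphi$ by $\rho\varphi$ and ${\cal F}_2$ by $\rho^{-1}{\cal F}_2$. This preserves self-adjointness, and all components now have the same weight $1+\eta$. On each end, $L$ converges to the corresponding operator of the cone in $\c^2$. In the normal frame obtained by applying $J$ to the unit vectors along $\partial_s$ and $\partial_\theta$, this operator has constant coefficients.

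We compute its indicial roots. On the functions $e^{\nu s+ik\theta}$ it acts by a matrix of the form
\[
\begin{pmatrix}Q&l\\ h&0\end{pmatrix},
\]
where $Q$ is a $2\times2$ block. The row $h$ represents the linearized constraint $d(\iota_\xi\omega)=0$, so it is a constant multiple of $(-ik,\nu+\alpha)$. The column $l$ represents the formal adjoint of the constraint. The determinant of the matrix is
\[
\pm\,(l_2,-l_1)\,Q\,(h_2,-h_1)^t .
\]
Up to a constant, $(h_2,-h_1)=(\nu+\alpha,ik)$ is the symbol of the map $F\mapsto J\nabla F$, for $F=e^{(\nu+\alpha)s+ik\theta}$. In the same way $(l_2,-l_1)$ is the symbol of its adjoint. So the determinant is a constant multiple of the symbol of the Hessian of (\ref{lag}) on the fields $J\nabla F$.

The cone is critical for (\ref{lag}), and the second term of (\ref{lag}) vanishes along Hamiltonian deformations. This Hessian is therefore the Hamiltonian second variation of area. By Oh's formula [O] (see also [SW, Proposition 7.2]) it equals
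\[
\int\left((\Delta F)^2-2\langle\sigma(\nabla F,\nabla F),H\rangle+\langle J\nabla F,H\rangle^2\right)dA ,
\]
where $\sigma$ is the second fundamental form. The only non-zero component of $\sigma$ is the one along the link. It equals $H$, which is parallel to $J\partial_\theta$ and has length $|m|/(\alpha\rho)$. Hence the second variation is
\[
\frac1{\alpha^2}\int e^{-2\alpha s}\left((F_{ss}+F_{\theta\theta})^2-m^2F_\theta^2\right)ds\,d\theta .
\]
Using $4\alpha^2+m^2=(p+q)^2$, we find that the determinant is a non-zero constant times
\begin{eqnarray*}
\lefteqn{\left((\nu+\alpha)^2-k^2\right)\left((\nu-\alpha)^2-k^2\right)-m^2k^2}\\
&=&(\nu^2-\alpha^2-k^2)^2-(p+q)^2k^2\\
&=&\left(\nu^2-(k+p)(k+q)\right)\left(\nu^2-(k-p)(k-q)\right).
\end{eqnarray*}
For each $k$ the limit system is a system of ordinary differential equations with constant coefficients. So multiplicities of indicial roots are orders of vanishing of this polynomial.

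The roots of the second factor are real or purely imaginary. They satisfy $|\Re\nu|\leq\alpha$ exactly when $(k-p)(k-q)\leq pq$, that is, when $0\leq k\leq p+q$. The first factor is obtained by changing the sign of $k$. Thus the strip $|\Re\nu|\leq\alpha$ contains $4(p+q+1)$ roots, counted with multiplicity. We take $\eta$ so small that, on every end, no further root satisfies $|\Re\nu|\leq\alpha(1+\eta)$.

By self-adjointness, the indices of $L$ for the weights $1+\eta$ and $-1-\eta$ are opposite. Their difference is the number of roots between these weights. Therefore
\[
{\rm ind}\,L=-2\sum_i(p_i+q_i+1).
\]
Each point of $S$ adds eight parameters: the seven components of $c_i$ and the limit of $\varphi$ on the end. In the orientable case, the normalization of $\varphi$ lowers the index by one and the restriction of the target raises it by one. So the index on ${\cal X}_0$ is
\[
\sum_i\left(8-2(p_i+q_i+1)\right)=-2D .
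\]
The parameters $a_j$ add $b_1(\Sigma)$.$_\diamondsuit$

\begin{proposition}
There is a finite dimensional subspace $E_0\subset E$ such that $d{\cal F}(g_0,0):E_0\times{\cal X}_0\rightarrow\cal Y$ is surjective.
\end{proposition}
{\it Proof:\/} Adding a constant to $\varphi$ does not change $\cal F$. So the image of ${\cal X}_0$ contains that of $L$, which is closed and has finite codimension. It suffices to show that a functional which annihilates the image of $L$ and all the variations of the metric vanishes on $\cal Y$. By self-adjointness and elliptic regularity, such a functional is given by a smooth pair $(\xi^*,\varphi^*)$ with $L(\xi^*,\varphi^*)=0$.

Let $x\in\Sigma^*$ be an injective point of $\ell_0$. A small ball $B$ around $\ell_0(x)$ meets the surface in a single embedded disc. Let $\dot g$ be a variation of the metric supported in $B$, and suppose that $\dot g$ and the corresponding $\dot\omega$ vanish at the points of the disc. Then ${\cal F}_2$ and the second term of ${\cal F}_1$ do not change to first order. The area changes by $\frac12\int{\rm tr}\,\dot g\;dA$, with the trace taken over the tangent plane. Differentiating this in the direction $\xi^*$ gives
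\begin{equation}\label{orth}
\int\sum_{j=1}^2(\nabla_{\xi^*}\dot g)(e_j,e_j)\,dA=0,
\end{equation}
where $e_1,e_2$ is an orthonormal tangent frame.

Let $y$ be a function on $B$ which vanishes on the disc and has $dy\neq0$. Let $\chi\in C_0^\infty(B)$.

In case (a) the admissible variations are the symmetric tensors with $\dot g(J\cdot,J\cdot)=-\dot g$, and $\dot\omega=0$. Along the disc, the tensor which equals $g_0$ on the tangent plane and $-g_0$ on the normal plane has this property. Extend it to such a tensor $h$ on $B$, and take $\dot g=\chi\,y\,h$. The integrand in (\ref{orth}) is then $2\chi\,dy(\xi^*)$.

In case (b) take the variation of the potential to be $\chi y^3$. Then $\dot g$ and $\dot\omega$ vanish on the disc. The tensor $\nabla_{\xi^*}\dot g$ is $J$-invariant, so its trace over a Lagrangian plane is half of its full trace. The full trace of $\dot g$ is a non-zero constant times
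\[
\Delta(\chi y^3)=6\chi\,y\,|\nabla y|^2+O(y^2).
\]
So the integrand in (\ref{orth}) is a non-zero constant times $\chi|\nabla y|^2dy(\xi^*)$.

In both cases $\chi$ and $y$ are arbitrary, and so $\xi^*=0$ near $x$. As $\ell_0$ is simple, $\xi^*$ vanishes identically. The first component of $L(0,\varphi^*)=0$ now says that $d\varphi^*\wedge\ell_0^*(\iota_\zeta\omega)=0$ for all $\zeta$, and so $d\varphi^*=0$. If $\Sigma$ is not orientable, this forces $\varphi^*=0$. If it is orientable, $\varphi^*$ is constant and the functional vanishes on $\cal Y$.$_\diamondsuit$

\section{The singularities for a generic metric}

\begin{theorem}
Let $\cal G$ be the space of compatible metrics on a closed symplectic 4-manifold, or the space of Kaehler metrics in a fixed class on a compact complex surface. There is a residual subset ${\cal G}_0\subset\cal G$ with the following property. Let $g\in{\cal G}_0$, and let $\ell:\Sigma\rightarrow N$ be a simple singular H-minimal surface for $g$, whose branch points and singular points have types $(p_i,q_i)$. Then:
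\begin{enumerate}
\item $\sum_i(p_i+q_i-3)\leq\frac12\,b_1(\Sigma)$.
\item If $\ell$ is Lagrangian stationary, it has no branch points, and all its singular points are of type $(2,1)$ or $(1,2)$.
\end{enumerate}
\end{theorem}
{\it Proof:\/} Fix one of the spaces $\cal P$ for which $2D>b_1(\Sigma)$, and a point of it. By Proposition 1, $d_x{\cal F}$ has index $I<0$. Let $E_0$ be as in Proposition 2, and let $E'$ be a closed complement of $E_0$ in $E$. Write the metrics near $g_0$ as $g_0+e'+e$, with $e'\in E'$ and $e\in E_0$.

The derivative of $\cal F$ in $(e,x)$ is surjective, and its kernel has dimension $\dim E_0+I$. Apply the implicit function theorem with $e'$ as a continuous parameter. It shows that the zeros of $\cal F$ near $(g_0,0)$ are of the form
\[
\left(g_0+e'+e(e',y),\;x(e',y)\right).
\]
Here $e'$ lies in a closed neighborhood of $0$ in $E'$, and $y$ lies in a compact ball of dimension $\dim E_0+I$. The maps $e$ and $x$ are continuous, and they are $C^1$ in $y$.

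Let $\cal K$ be the set of the metrics $g_0+e'+e(e',y)$. It is closed, by compactness of the ball. For fixed $e'$, its intersection with $g_0+e'+E_0$ is a $C^1$ image of a ball of dimension less than $\dim E_0$, so it has measure zero. Hence $\cal K$ is nowhere dense.

By Lemma 3, a neighborhood of the given point of $\cal P$ projects into $\cal K$. Since $\cal P$ is separable and metrizable, countably many such neighborhoods cover it. So the projection of $\cal P$ to $\cal G$ is meager.

Next fix a space $\cal P$ with $D>0$, and consider its subspace of Lagrangian stationary surfaces. The same argument, with ${\cal X}_0$ in place of $\cal X$ and $I=-2D$, shows that this subspace also has meager projection.

Let ${\cal G}_0$ be the complement of the union of these countably many meager sets. For $g\in{\cal G}_0$, part 1 holds, and every simple Lagrangian stationary surface has $D=0$. Each term $p_i+q_i-3$ is non-negative, so $p_i+q_i=3$ for all $i$.$_\diamondsuit$

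\section{Area-minimizing Lagrangian surfaces}

By a {\em minimizer} we mean a non-constant, weakly conformal, weakly Lagrangian map of a closed connected Riemann surface into $N$ which minimizes area among the Lagrangian maps homotopic to it, as in [SW]. We use the following results of Schoen and Wolfson ([SW], Section 4 and in particular Theorem 4.10, Theorem 7.1, and Propositions 7.3 and 7.5).

A minimizer is Lipschitz, and it is a smooth immersion outside a finite set. At a point of that set its rescalings converge, along subsequences, to a unitary image of some $u_{p,q}$ with $|p-q|\leq1$. The convergence is strong in $W^{1,2}_{loc}$, and so it is smooth away from the origin by their small excess regularity theorem.

The type does not depend on the subsequence. Indeed, $p-q$ is the winding number of $\beta$ around the point. Moreover, the limit points of the continuous function $M'/M$ of Lemma 1 form a connected set, and each of them is of the form $\sqrt{pq}$. Thus a minimizer is a singular H-minimal surface in the sense of Definition 1. It is Lagrangian stationary, since Lagrangian deformations supported in its regular part preserve the homotopy class.

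\begin{corollary}
Let $g\in{\cal G}_0$. Every minimizer is a branched covering of a surface which is immersed outside finitely many points of type $(2,1)$. Each of its non-flat tangent cones is the cone of type $(2,1)$ with multiplicity one. If its homology class is not divisible by any integer greater than one, the minimizer has no branch points.
\end{corollary}
{\it Proof:\/} The first assertion follows from Lemma 2 and Theorem 1. It implies that a non-flat singular point has type $(2k,k)$, up to orientation, and the condition $|p-q|\leq1$ gives $k=1$.

If the surface $\Sigma'$ of Lemma 2 is not orientable, then $\ell_*[\Sigma]=0$. If it is orientable, then $\ell_*[\Sigma]$ is divisible by the degree of $\pi$. So in the last assertion $\pi$ has degree one and $\ell$ is simple.$_\diamondsuit$
\vspace{0.2cm}

The Lagrangian homology of $N$ is the subgroup of $H_2(N,\z)$ on which $[\omega]$ vanishes. By [SW, Theorem 8.1] it is generated by the classes of Lagrangian stationary surfaces of the kind just described. Replacing each of them by the simple surface that it covers, and discarding those whose class is zero, we obtain the following result.

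\begin{corollary}
For $g\in{\cal G}_0$, the Lagrangian homology of $N$ is generated by simple, oriented, Lagrangian stationary surfaces which have no branch points and whose only singularities are finitely many cones of type $(2,1)$.
\end{corollary}

\begin{remark}
{\rm The points of type $(2,1)$ cannot be removed from these statements. If $\Sigma$ is oriented, its Lagrangian tangent planes trivialize the pull-back of the canonical bundle over $\Sigma^*$. The winding number of this trivialization at $x_i$ is $p_i-q_i$, up to a common sign. Hence $|\sum_i(p_i-q_i)|=|c_1(N)\cdot\ell_*[\Sigma]|$. So whenever $c_1(N)$ does not vanish on the Lagrangian homology, some of the generators in Corollary 2 are singular. This happens for $\s^2\times\s^2$ with factors of areas $1$ and $2$.}
\end{remark}

\begin{remark}
{\rm The conclusion of Theorem 1 does not hold for every metric. Apply the construction of [CLU, Theorem 1] to the Legendre curve $\gamma_{p,q}$ and a point. It gives the Lagrangian sphere
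\[
(t,\theta)\longmapsto[(\cos t\;\gamma_{p,q}(\theta),\sin t)]\in\c\p^2,\qquad |t|\leq\pi/2 .
\]
Its induced metric is $dt^2+pq\cos^2t\,d\theta^2$, and the angle of its Legendrian lift is $(p-q)\theta$ plus a constant. So $\tau$ is a constant multiple of $dt/\cos t$, and the sphere is Lagrangian stationary for the Fubini-Study metric. It has singular points of types $(p,q)$ and $(q,p)$ at $t=\pm\pi/2$, and it is simple when $p$ and $q$ are coprime and $p-q$ is odd. By Theorem 1, if $p+q>3$, no simple H-minimal sphere with such a point exists for a generic Kaehler metric on $\c\p^2$.}
\end{remark}

\end{document}
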